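\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1. }}{\hfill$\Box$\par}
\newcommand{\heading}[1]{\par\medskip\noindent\textbf{#1}}
\newcommand{\SF}{\mathrm{SF}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\bt}{\mathbf{t}}
\begin{document}

\begin{center}
\Large The Asymptotic Expansion of the Number of Sum-free Sets
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent Green and Sapozhenko proved that $\{1,\dots,N\}$ has $(c(N)+o(1))2^{N/2}$ sum-free subsets, where $c(N)$ depends only on the parity of $N$. We show that the error in this formula has exact order $6^{N/6}$, and we find the complete asymptotic expansion. It is a convergent series of infinitely many exponentials with non-zero periodic coefficients. The bases $2^{1/2},6^{1/6},192^{1/18},\dots$ are explicit and decrease to $1.3371\ldots$.
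\end{abstract}

\heading{1. Introduction.} A set of integers is \emph{sum-free} if it contains no solution to $x+y=z$. Write $\SF(N)$ for the family of sum-free subsets of $[N]=\{1,\dots,N\}$. Cameron and Erd\H{o}s \cite{CE} counted the members of $\SF(N)$ whose elements all exceed $N/3$, and conjectured that $|\SF(N)|=O(2^{N/2})$. Alon \cite{Alon}, Calkin \cite{Calkin}, and Erd\H{o}s and Granville obtained the estimate $2^{N/2+o(N)}$. The conjecture was then proved by Green \cite{Green} and independently by Sapozhenko \cite{Sap}, in the stronger form
\begin{equation}\label{GS}
|\SF(N)|=c(N)2^{N/2}+o(2^{N/2}),
\end{equation}
where $c(N)$ depends only on the parity of $N$.

Several related counts have been made since. Alon, Balogh, Morris and Samotij \cite{ABMS} bounded the number of sum-free sets of each size. Balogh, Liu, Sharifzadeh and Treglown \cite{BLST1,BLST2} counted maximal sum-free sets, Tran \cite{Tran} counted unions of two sum-free sets, and Ghosal \cite{Ghosal} treated the square grid. The arguments of \cite{Green} and \cite{ABMS} show that various kinds of sum-free set are exponentially rare. As far as we know, however, the order of the error in \eqref{GS} has not been determined.

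In this paper we find the second term of \eqref{GS}, and all the subsequent terms of the asymptotic expansion. For $r\ge0$ put
\[
\lambda_r=\sqrt2\,\prod_{j=1}^{r}\Big(1-\frac1{(j+1)^2}\Big)^{1/(2\cdot3^j)}.
\]
Thus $\lambda_0=\sqrt2$, $\lambda_1=6^{1/6}=1.348\ldots$ and $\lambda_2=192^{1/18}=1.339\ldots$. The sequence decreases strictly to a limit $\lambda=1.3371\ldots$.

\begin{theorem}\label{main}
There are real numbers $c_r(N)$, depending only on $r$ and on the residue of $N$ modulo $2\cdot3^r$, such that
\[
|\SF(N)|=\sum_{r=0}^{\infty}c_r(N)\lambda_r^N+o(\lambda^N).
\]
For every $N$ we have $c_0(N)>0$, and $(-1)^{r-1}c_r(N)>0$ for all $r\ge1$. Moreover $|c_r(N)|\le C^{r+1}/r!$ for an absolute constant $C$.
\end{theorem}

The coefficients are given by the series \eqref{coeff} below. Since none of them vanishes, the error made by keeping only the terms with $r<R$ has exact order $\lambda_R^N$, for every fixed $R$. For example,
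\[
|\SF(N)|=c(N)2^{N/2}+c_1(N)6^{N/6}-\big(|c_2(N)|+o(1)\big)192^{N/18}.
\]
The presence of infinitely many terms has the following consequence.

\begin{corollary}\label{cor}
The series $\sum_N|\SF(N)|x^N$ continues meromorphically to the disc $|x|<1/\lambda$, with a simple pole at each point $1/\lambda_r$, and to no larger disc about the origin. The sequence $|\SF(N)|$ satisfies no non-trivial linear recurrence with coefficients polynomial in $N$.
\end{corollary}

\heading{2. A strategy for finding the lower-order terms.} Let $A\in\SF(N)$ have least element $m\le N/2$, and put $k=N-2m$. In a solution of $x+y=z$ within $[m,N]$, the summands lie in the window $[m,m+k]$ and the sum lies in the window $[2m,2m+k]$. Translating both windows to the origin and omitting their left endpoints, we obtain from $A$ two disjoint sets $X,Z\subseteq[k]$ with $(X+X)\cap Z=\emptyset$. The same operation can now be applied to the least element of $X$, and so on. The proof has three parts.

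Part I. In \S3 we define a sequence of weighted counting problems, indexed by a \emph{level} $r$, such that the operation takes level $r$ to level $r+1$. Level $0$ is the original problem. The reduction is exact if the windows are disjoint. If they overlap a little there is a correction, which we compute. At every positive level the overlap can only reduce the count, and this gives an upper bound of the right order by an elementary argument.

Part II. At level $0$ the overlap can increase the count, as the sets of odd numbers show. In \S4 we handle this level using Green's family of almost sum-free sets and a structure theorem of Deshouillers, Freiman, S\'os and Temkin.

Part III. In \S5 we iterate the reduction and sum the errors over all levels. The term $c_r(N)\lambda_r^N$ arises when the windows just overlap $r$ times in succession. This happens when the $r$ smallest elements of $A$ are close to $N/3,\,4N/9,\,\dots,\,(1-3^{-r})N/2$.

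Intervals are intervals of integers, and $[0]=\emptyset$. Congruences with no stated modulus are modulo $2$, and $\epsilon(d)\in\{0,1\}$ is the parity of $d$. Dependence on the level will matter, so we write $O^*(Y)$ for a quantity of modulus at most $C^{r+1}Y$, with $C$ absolute. We put
\[
p_r=\frac1{r+2},\qquad q_r=1-p_r^2,\qquad \sigma_0=1,\qquad \sigma_r=-\frac1{(r+1)^2}\quad(r\ge1).
\]

\heading{3. Sum-free pairs. Removing the least element.} Call a pair of sets $(X,Z)$ \emph{sum-free} if $(X+X)\cap Z=\emptyset$. For $d\ge0$ we define the \emph{random pair of level $r$ on $[d]$} as follows. If $r=0$, then $X=Z$ is a uniformly random subset of $[d]$. If $r\ge1$, then each point of $[d]$ independently belongs to $X$ alone with probability $p_r$, to $Z$ alone with probability $p_r$, and otherwise to neither. For $T\subseteq[0,d]$ let
\[
F_r(d;T)=(1-p_r)^{-d/2}\,\PP\big((X,Z)\text{ is sum-free and }d-T\subseteq Z\big).
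\]
This is zero if $d\in T$. We omit $T$ from the notation when it is empty. In particular
\[
F_0(N)=2^{-N/2}|\SF(N)|.
\]
For $0\le k<d$ with $k\equiv d$, let $F_r(d,k;T)$ be the contribution to $F_r(d;T)$ of the pairs with $\min X=(d-k)/2$. A pair in which $X$ misses $[1,d/2]$ is automatically sum-free. Hence, if $T\subseteq[0,d/2)$,
\begin{equation}\label{decomp}
F_r(d;T)=(1-p_r)^{-\epsilon(d)/2}p_r^{|T|}+\sum_{0\le k<d,\ k\equiv d}F_r(d,k;T).
\end{equation}
We shall compare $F_r(d,k;T)$ with the quantity
\[
H_r(k;T)=p_r^{1+|T\cap(k,\infty)|}\,q_r^{k/2}\,F_{r+1}\big(k;T\cap[0,k]\big),
\]
which is defined for every finite set $T$ of non-negative integers and does not involve $d$.

Two more quantities will measure the error in this comparison. Let $U_r(d,t)$ be the contribution to $F_r(d)$ of the pairs in which $X$ meets $[t]$. Let $V_r(d,k)$ be the contribution to $F_r(d,k)$ of the pairs in which $X$ meets $(m,k]$, where $m=(d-k)/2$.

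\begin{lemma}\label{step}
Let $0\le k<d$ and $k\equiv d$. Put $m=(d-k)/2$ and $t=k-m=(3k-d)/2$, and let $T\subseteq[0,m)$.
\begin{enumerate}
\item If $t<0$, then $F_r(d,k;T)=H_r(k;T)$.
\item If $0\le t<m$, then
\[
\big|F_r(d,k;T)-H_r(k;T)-\sigma_rH_r(k;T\cup\{t\})\big|\le V_r(d,k)+2p_rq_r^{k/2}U_{r+1}(k,t).
\]
\item If $r\ge1$, then $F_r(d,k)\le H_r(k)$. If also $0\le t<m$, then
\[
V_r(d,k)\le p_rq_r^{k/2}U_{r+1}(k,t).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $p=p_r$ and $q=q_r$. Let $\xi_i$ be the indicator of $m+i\in X$ for $1\le i\le k$, and let $\zeta_i$ be the indicator of $2m+i\in Z$ for $0\le i\le k$. The event $\min X=m$ has probability $p(1-p)^{m-1}$ and depends only on the points of $[m]$. When it occurs, the pair is sum-free if and only if
\begin{equation}\label{omega}
\zeta_0=0,\qquad \xi_i\zeta_i=0\quad(i\in[k]),\qquad \xi_i\xi_j\zeta_{i+j}=0\quad(i,j,i+j\in[k]).
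\end{equation}
Let $\Omega$ be the event \eqref{omega}, and put $\gamma=p(1-p)^{-k/2-1}$. Then
\[
F_r(d,k;T)=\gamma\,\PP(\Omega\text{ and }d-T\subseteq Z).
\]
Each $\xi_i$ and $\zeta_i$ has mean $p$. They are independent, except that for $0\le i\le t$ the variables $\xi_{m+i}$ and $\zeta_i$ refer to the same point $2m+i$.

Let $\QQ$ be the law under which all these variables are independent with mean $p$. Put $X'=\{i\in[k]:\xi_i=1\}$ and $Z'=\{i\in[k]:\zeta_i=1\}$. Under $\QQ$, the first two conditions in \eqref{omega} hold with probability $(1-p)q^k$. Conditioned on them, $(X',Z')$ is the random pair of level $r+1$ on $[k]$, because $p(1-p)/q=p_{r+1}$. Also
\[
\gamma(1-p)q^k=pq^{k/2}(1-p_{r+1})^{-k/2}.
\]
It follows that, for any family $\mathcal P$ of pairs,
\begin{equation}\label{key}
\gamma\,\QQ\big(\Omega\text{ and }(X',Z')\in\mathcal P\big)=pq^{k/2}\times\big(\text{the contribution of $\mathcal P$ to }F_{r+1}(k)\big).
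\end{equation}

(i) Here the variables do have law $\QQ$. For $u\in T$ with $u\le k$, the condition $d-u\in Z$ says that $\zeta_{k-u}=1$. For $u\in T$ with $u>k$, the point $d-u$ lies strictly between $m+k$ and $2m$, so the condition contributes an independent factor $p$. Now apply \eqref{key}.

(ii) We have $T\subseteq[0,k)$, and the condition $d-T\subseteq Z$ involves only variables $\zeta_i$ with $i>t$. Split the event ``$\Omega$ and $k-T\subseteq Z'$'' into the part $\Omega_0$ on which $\xi_1=\dots=\xi_t=0$, and the remainder $\Omega_1$.

The event $\Omega_0$ does not depend on $\zeta_1,\dots,\zeta_t$. When these variables are discarded, the only dependence left is between $\xi_m$ and $\zeta_0$. These two enter $\Omega_0$ only through the condition $\zeta_0=\xi_m\zeta_m=0$, since $m+j\le k$ forces $j\le t$ and hence $\xi_j=0$. Fix all the other remaining variables, among them $\zeta_m$. If $\zeta_m=0$, the condition has probability $1-p$ under both laws. If $\zeta_m=1$, it has probability $(1-p)^2$ under $\QQ$, while under $\PP$ it has probability $1/2$ for $r=0$ and $1-2p$ for $r\ge1$. In both cases the latter probability is $(1+\sigma_r)(1-p)^2$. Therefore
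\[
\PP(\Omega_0)=\mathbb E_{\QQ}\big[(1+\sigma_r\zeta_m)1_{\Omega_0}\big].
\]
On the other hand $m=k-t$, so \eqref{key} gives
\[
H_r(k;T)+\sigma_rH_r(k;T\cup\{t\})=\gamma\,\mathbb E_{\QQ}\big[(1+\sigma_r\zeta_m)1_{\Omega_0\cup\Omega_1}\big].
\]
The difference to be estimated is thus at most $\gamma\PP(\Omega_1)+2\gamma\QQ(\Omega_1)$ in modulus. The first term is at most $V_r(d,k)$. By \eqref{key}, the second is at most $2pq^{k/2}U_{r+1}(k,t)$.

(iii) Let $0\le i\le t$. Since $r\ge1$, the variables $\xi_{m+i}$ and $\zeta_i$ are never both $1$, so their covariance is $-p^2$. No single equation in \eqref{omega} involves both of them. When all other variables are fixed, $1_\Omega$ therefore has the form $f(\xi_{m+i})g(\zeta_i)$ with $f$ and $g$ non-increasing, and
\[
\mathbb E[fg]-\mathbb Ef\,\mathbb Eg=-p^2\big(f(1)-f(0)\big)\big(g(1)-g(0)\big)\le0.
\]
So making these two variables independent cannot decrease the probability of $\Omega$. Doing this for each $i$ in turn gives $\PP(\Omega)\le\QQ(\Omega)$, which is the first assertion. If $0\le t<m$, then none of $\xi_1,\dots,\xi_t$ belongs to a dependent pair. The same argument then applies to the event that $\Omega$ holds and $X'$ meets $[t]$, and gives the second assertion.
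\end{proof}

Part (iii) is already enough to bound the counts at all positive levels.

\begin{proposition}\label{bounded}
For $r\ge1$ and $d\ge0$ we have $F_r(d)\le\sqrt2\,e^{r+2}$.
\end{proposition}

\begin{proof}
By \eqref{decomp} and Lemma \ref{step}(iii),
\[
F_r(d)\le\sqrt2+\sum_{0\le k<d,\ k\equiv d}p_rq_r^{k/2}F_{r+1}(k).
\]
Iterating, we get
\[
F_r(d)\le\sqrt2\sum_{j\ge0}\ \sum_{\substack{d>k_1>\dots>k_j\ge0\\ k_1,\dots,k_j\equiv d}}\ \prod_{i=1}^jp_{r+i-1}\,q_{r+i-1}^{k_i/2}.
\]
Write $\lfloor k_i/2\rfloor=g_i+\dots+g_j$. The $g_i$ are non-negative integers and determine the $k_i$. Summing over them freely shows that the inner sum is at most
\[
\prod_{i=1}^j\frac{p_{r+i-1}}{1-q_rq_{r+1}\cdots q_{r+i-1}}.
\]
Since $q_s=(s+1)(s+3)/(s+2)^2$, the product in the denominator telescopes, and
\[
1-q_r\cdots q_{r+i-1}=1-\frac{(r+1)(r+i+2)}{(r+2)(r+i+1)}=\frac{i}{(r+2)(r+i+1)}.
\]
The inner sum is therefore at most $(r+2)^j/j!$, and the result follows.
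\end{proof}

At level $1$ all $3^d$ disjoint pairs are equally likely, so $6^{d/2}F_1(d)$ is the number of disjoint sum-free pairs in $[d]$. In the theory of numerical semigroups these pairs appear as Kunz words of depth at most three. Li \cite{Li}, developing a graph homomorphism method of Zhu \cite{Zhu}, showed that there are $6^{d/2+o(d)}$ of them.

We record some consequences of Proposition \ref{bounded}. For $r\ge0$, real $y\ge0$ and any $T$, summing a geometric series gives
\begin{equation}\label{tail}
\sum_{k\ge y}H_r(k;T)=O^*(q_r^{y/2}).
\end{equation}
We may therefore define
\begin{equation}\label{G}
G_r(d;T)=(1-p_r)^{-\epsilon(d)/2}p_r^{|T|}+\sum_{k\ge0,\ k\equiv d}H_r(k;T).
\end{equation}
This is positive, is $O^*(1)$, and depends on $d$ only through its parity.

Next, in the situation of Lemma \ref{step}(ii) we have $k-2t=d-2k>0$. A pair counted by $U_{r+1}(k,t)$ has $\min X=(k-k')/2$ for some $k'\ge k-2t$. So Lemma \ref{step}(iii) and \eqref{tail}, both at level $r+1$, give
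\begin{equation}\label{U}
U_{r+1}(k,t)=O^*\big(q_{r+1}^{(d-2k)/2}\big)\qquad(r\ge0).
\end{equation}

We can now prove the formula which is to be iterated.

\begin{proposition}\label{rec}
Let $r\ge1$, $0<D\le d$ and $T\subseteq[0,(d-D)/2]$. Then
\[
F_r(d;T)=G_r(d;T)+\sigma_rp_r\sum_{\substack{d/3\le k<D/2\\ k\equiv d}}q_r^{k/2}F_{r+1}\big(k;T\cup\{\tfrac{3k-d}2\}\big)+O^*(q_r^{D/4}).
\]
\end{proposition}

\begin{proof}
We compare \eqref{decomp} with \eqref{G} term by term. By Lemma \ref{step}(iii) and \eqref{tail}, the terms with $k\ge D/2$ contribute $O^*(q_r^{D/4})$ to each.

Let $k<D/2$, and define $m$ and $t$ as in Lemma \ref{step}. Then $T\subseteq[0,m)$ and $t<m$. If $k<d/3$, the two terms agree by part (i) of the lemma. If $k\ge d/3$, then $T\cup\{t\}\subseteq[0,k)$, and part (ii) supplies the displayed correction. By part (iii) and \eqref{U}, its error is
\[
O^*\big(q_r^{k/2}q_{r+1}^{(D-2k)/2}\big)=O^*\Big(q_r^{D/4}\,\big(q_{r+1}^2/q_r\big)^{(D-2k)/4}\Big).
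\]
With $n=r+2\ge3$ we have
\[
q_r-q_{r+1}^2=\frac2{(n+1)^2}-\frac1{(n+1)^4}-\frac1{n^2}\ge\Big(\frac98-\frac1{16}-1\Big)\frac1{n^2}=\frac1{16n^2}.
\]
Hence $q_{r+1}^2/q_r\le1-1/(16n^2)$, and these errors sum to $O^*(q_r^{D/4})$.
\end{proof}

\heading{4. Sum-free sets with a small element.} Our aim in this section is a version of Proposition \ref{rec} for level $0$. We quote three results. An \emph{additive triple} is a solution of $x+y=z$.

(a) (Green \cite[Proposition 6]{Green}.) There is a family $\mathcal W$ of $2^{o(N)}$ subsets of $[N]$, each having $o(N^2)$ additive triples, such that every sum-free subset of $[N]$ lies in a member of $\mathcal W$.

(b) (Green \cite[Corollary 1.6]{GreenReg}.) A subset of $[N]$ with $o(N^2)$ additive triples is the union of a sum-free set and a set of size $o(N)$.

(c) (Deshouillers, Freiman, S\'os and Temkin \cite{DFST}.) If $B\in\SF(N)$, then $|B|\le2N/5+O(1)$, or $B$ consists of odd numbers, or $\min B\ge|B|$.

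The idea of combining these three results is taken from \cite{BLST1}. The counting by pairs and triples in the next proof refines the counting by pairs at the end of \cite{Green}.

Put $\mu=18^{1/10}=1.335\ldots$. Since the $q_s$ increase, we have
\begin{equation}\label{mu}
\lambda>\lambda_2\,(15/16)^{1/36}>1.336>\mu.
\end{equation}

\begin{proposition}\label{structure}
There is a function $\eta=\eta(N)\to0$ with the following property. With at most $\mu^{N+o(N)}$ exceptions, every $A\in\SF(N)$ either consists of odd numbers, or satisfies both $A\subseteq(3N/10,N]$ and $|A\cap[1,2N/5]|\le\eta N$.
\end{proposition}

\begin{proof}
By (a) and (b) there is $\eta\to0$ such that each member of $\mathcal W$ can be written as $B\cup E$, with $B$ sum-free and $|E|\le\eta N$. There are $2^{o(N)}$ ways to choose such a member containing $A$, together with the set $A\setminus B\subseteq E$. So it is enough to fix $B$ and count the possibilities for $A\cap B$ when $A$ is an exception. By (c) there are three cases.

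Case 1. $|B|\le2N/5+O(1)$. There are $O(16^{N/10})$ possibilities.

Case 2. $B$ consists of odd numbers. Fix an even element $y$ of $A$, in at most $N$ ways. Join two distinct odd numbers in $[N]$ if their sum or difference is $y$. Then $A\cap B$ is an independent set in this graph. The only possible neighbours of $x$ are $x+y$ and $|x-y|$, and the second is a neighbour unless $x=y/2$. So all vertices but at most one can be partitioned into paths with two or three vertices. These paths have $3$ and $5<3^{3/2}$ independent sets respectively. There are thus $O(3^{N/4})$ possibilities, and $3^{1/4}<\mu$.

Case 3. $b=|B|>2N/5$ and $B\subseteq[b,N]$. Then $b\le(N+1)/2$, and $A\cap[1,2N/5]\subseteq E$. So an exception has least element $m\le3N/10$. Fix $m$, and note that no two elements of $A$ differ by $m$.

Partition $[b,N]$ into its residue classes modulo $m$. The number of classes with just one element is
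\[
\max\big(0,\,2m-(N-b+1)\big)\le b-2N/5.
\]
Regard each of these as a block, and cut the other classes into blocks of two or three consecutive terms.

Consider a block of size two or three with $u$ points in $B$ and $v$ points outside $B$. The set $A\cap B$ can meet it in at most $3^{u/2}(4/3)^v$ ways. For $v=0$ this is the count used in Case 2. For $v\ge1$ we have $u\le2$, and the trivial bound $2^u$ suffices. For a block of size one the same bound holds with an extra factor $(4/3)^{1/2}$. As $[b,N]$ has $N+1-2b$ points outside $B$, the number of possibilities is at most
\[
3^{b/2}\Big(\frac43\Big)^{N+1-2b+(b-2N/5)/2}=\Big(\frac98\Big)^{b}\Big(\frac43\Big)^{4N/5+1}.
\]
This is $O(\mu^N)$, because $b\le(N+1)/2$ and $(9/8)^5(4/3)^8=18$.
\end{proof}

\begin{proposition}\label{zero}
We have
\[
F_0(N)=2^{\epsilon(N)/2}+G_0(N)+\sigma_0p_0\sum_{\substack{N/3\le k<N/2\\ k\equiv N}}q_0^{k/2}F_1\big(k;\{\tfrac{3k-N}2\}\big)+O\big(2^{-N/2}\mu^{N+o(N)}\big).
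\]
\end{proposition}

\begin{proof}
Call a quantity \emph{negligible} if it can be absorbed in the error term, and note that $2^{-N/2}\mu^N=q_0^{N/5}$. We use \eqref{decomp}, writing $m=(N-k)/2$ and $t=(3k-N)/2$.

There are $O(2^{7N/20})$ sets of odd numbers in $(3N/10,N]$, and we add them to the exceptions in Proposition \ref{structure}. The terms of \eqref{decomp} with $k\ge2N/5$ correspond to the sets with $m\le3N/10$. Up to exceptions, these are precisely the $2^{\lceil N/2\rceil}$ sets of odd numbers. So these terms contribute $2^{\epsilon(N)/2}$ with negligible error. By \eqref{tail}, the terms with $k\ge2N/5$ in $G_0(N)$ and in the displayed sum are negligible.

For $k<2N/5$ we apply parts (i) and (ii) of Lemma \ref{step}. It remains to show that $q_0^{k/2}U_1(k,t)$ and $V_0(N,k)$ are negligible, uniformly for $N/3\le k<2N/5$. For the first, \eqref{U} and the inequality $q_0<q_1^2$ give
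\begin{equation}\label{U1}
q_0^{k/2}U_1(k,t)=O\big(q_0^{k/2}q_1^{(N-2k)/2}\big)=O\big((q_0q_1)^{N/6}\big).
\end{equation}
This is negligible, as $(2/3)^{1/6}<(3/4)^{1/5}$.

Now $2^{N/2}V_0(N,k)$ is the number of $A\in\SF(N)$ with least element $m$ which meet $(m,k]=(m,m+t]$. We may ignore the exceptions. Each remaining $A$ has at most $\eta N$ elements in $(m,k]$, since $k<2N/5$. Delete all of these but the smallest. We obtain a member of the family $\mathcal A$ of sum-free subsets of $[N]$ having least element $m$ and exactly one element in $(m,k]$. Each member of $\mathcal A$ arises at most $2^{o(N)}$ times, so it suffices to bound $|\mathcal A|$.

For $A\in\mathcal A$ put $X'=(A-m)\cap[k]$ and $Z'=(A-2m)\cap(t,k]$. These sets determine $A$, because $m+k=2m+t$. The set $X'\cap[t]$ has a single element $a$. For every $Y\subseteq[t]\setminus\{a,2a\}$, the pair $(X',Z'\cup Y)$ is disjoint and sum-free, and it determines both $A$ and $Y$. There are $6^{k/2}U_1(k,t)$ disjoint sum-free pairs in $[k]$ whose first set meets $[t]$. Hence
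\[
|\mathcal A|\le2^{2-t}\,6^{k/2}U_1(k,t)=4\cdot2^{N/2}q_0^{k/2}U_1(k,t),
\]
and \eqref{U1} completes the proof.
\end{proof}

\heading{5. Summing over the levels.} We first set up notation for $r$ successive applications of Propositions \ref{zero} and \ref{rec}. Given a sequence $\bt=(t_0,\dots,t_{r-1})$ of non-negative integers, define
\[
d_0=N,\qquad d_{s+1}=\frac{d_s+2t_s}3\quad(0\le s<r),
\]
and put
\[
T(\bt)=\{t_0,\dots,t_{r-1}\},\qquad D(\bt)=d_r-2\sum_{s<r}t_s,\qquad w(\bt)=\prod_{s<r}q_s^{d_{s+1}/2}.
\]
Let $\mathcal T_r(N)$ be the set of sequences with
\[
N+2\sum_{s<r}3^st_s\equiv0\pmod{3^r}.
\]
This condition says that $d_r$ is an integer. Since $d_s=3d_{s+1}-2t_s$, all the $d_s$ are then positive integers of the same parity as $N$.

For $r\ge1$ let
\[
a_r=\prod_{s<r}\sigma_sp_s=\frac{(-1)^{r-1}}{(r+1)!\,(r!)^2},
\]
and define
\begin{align*}
S_r&=a_r\sum_{\bt\in\mathcal T_r(N),\ D(\bt)>0}w(\bt)\,F_r\big(d_r;T(\bt)\big),\\
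M_r&=a_r\sum_{\bt\in\mathcal T_r(N)}w(\bt)\,G_r\big(N;T(\bt)\big).
\end{align*}
The term containing the sum in Proposition \ref{zero} is exactly $S_1$.

The numbers $M_r$ will be our main terms. Since $d_{j+1}=3^{-j-1}(N+2\sum_{s\le j}3^st_s)$, we have
\[
w(\bt)=\Big(\frac{\lambda_r}{\sqrt2}\Big)^N\prod_{s<r}\theta_{s,r}^{t_s},\qquad\text{where}\quad\theta_{s,r}=\prod_{j=s}^{r-1}q_j^{3^{s-j-1}}.
\]
We therefore define $c_0(N)=2^{\epsilon(N)/2}+G_0(N)$ and, for $r\ge1$,
\begin{equation}\label{coeff}
c_r(N)=a_r\sum_{\bt\in\mathcal T_r(N)}G_r\big(N;T(\bt)\big)\prod_{s<r}\theta_{s,r}^{t_s},
\end{equation}
so that $M_r=2^{-N/2}c_r(N)\lambda_r^N$.

\begin{lemma}\label{coefflem}
The series \eqref{coeff} converges, and $c_r(N)$ depends only on $r$ and on $N$ modulo $2\cdot3^r$. We have $c_0(N)>0$, $(-1)^{r-1}c_r(N)>0$ for $r\ge1$, and $c_r(N)=O^*(1/r!)$.
\end{lemma}

\begin{proof}
The set $\mathcal T_r(N)$ is non-empty and depends only on $N$ modulo $3^r$. The numbers $G_r(N;T)$ are positive and depend on $N$ only through its parity. This gives the periodicity and the signs. Next, $\theta_{s,r}\le q_s^{1/3}\le1-p_s^2/3$. The sum in \eqref{coeff} is therefore at most
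\[
O^*(1)\prod_{s<r}3(s+2)^2=O^*\big((r!)^2\big),
\]
while $|a_r|\le(r!)^{-3}$.
\end{proof}

The last step is to show that the errors from all the levels together are smaller than every main term.

\begin{proposition}\label{errors}
We have $\displaystyle\sum_{r\ge1}|S_r-M_r-S_{r+1}|=o\big(2^{-N/2}\lambda^N\big)$.
\end{proposition}

\begin{proof}
Let $r\ge1$ and $\bt\in\mathcal T_r(N)$. The extensions $(\bt,t_r)\in\mathcal T_{r+1}(N)$ correspond bijectively to the integers $k=d_{r+1}$ with $k\ge d_r/3$ and $k\equiv N$, by way of $t_r=(3k-d_r)/2$. They satisfy
\begin{equation}\label{drop}
D(\bt,t_r)=D(\bt)-2k.
\end{equation}
Thus an extension appears in $S_{r+1}$ if and only if $k<D(\bt)/2$, and in that case $\bt$ appears in $S_r$.

Apply Proposition \ref{rec} to each term of $S_r$, with $d=d_r$, $D=D(\bt)$ and $T=T(\bt)$. By the previous paragraph the corrections add up to $S_{r+1}$. The terms $G_r$ add up to $M_r$, except that the sequences with $D(\bt)\le0$ are missing. For these we use $G_r=O^*(1)$. Writing $D_+=\max(D,0)$, we obtain
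\begin{equation}\label{err}
S_r-M_r-S_{r+1}=O^*\Big((r!)^{-3}\sum_{\bt\in\mathcal T_r(N)}w(\bt)\,q_r^{D_+(\bt)/4}\Big).
\end{equation}

Put $\kappa_s=-\log q_s$ and $K_s=\sum_{j\ge0}3^{-j-1}\kappa_{s+j}$. The $\kappa_s$ decrease strictly, and
\[
3K_s=\kappa_s+K_{s+1},\qquad 0<K_s<\kappa_s/2,\qquad e^{-K_0/2}=\lambda/\sqrt2.
\]
The first of these relations gives
\[
\kappa_sd_{s+1}=K_sd_s-K_{s+1}d_{s+1}+2K_st_s.
\]
Summing over $s<r$ and exponentiating, we find that
\begin{equation}\label{telescope}
w(\bt)\,e^{-K_rD(\bt)/2}=2^{-N/2}\lambda^N\prod_{s<r}e^{-(K_s-K_r)t_s}.
\end{equation}
Let $\phi_r(D)=\exp(K_rD/2-\kappa_rD_+/4)$. Then $\phi_r(D)\le1$ for all real $D$, and $\phi_r(D)\to0$ as $D\to\infty$. By \eqref{err} and \eqref{telescope},
\begin{equation}\label{err2}
\frac{S_r-M_r-S_{r+1}}{2^{-N/2}\lambda^N}=O^*\Big((r!)^{-3}\sum_{t_0,\dots,t_{r-1}\ge0}\phi_r\big(D(\bt)\big)\prod_{s<r}e^{-(K_s-K_r)t_s}\Big).
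\end{equation}

For $s<r$ we have
\[
K_s-K_r\ge\frac{\kappa_s-\kappa_r}3\ge\frac{p_s^2-p_r^2}3\ge\frac{r-s}{3(s+2)^2(r+2)}.
\]
Also $(1-e^{-x})^{-1}\le1+1/x$ for $x>0$. So, even with $\phi_r$ replaced by $1$, the sum in \eqref{err2} is at most
\[
\prod_{s<r}\frac{4(s+2)^2(r+2)}{r-s}=4^r\big((r+1)!\big)^2\frac{(r+2)^r}{r!}=O^*\big((r!)^2\big).
\]
The right side of \eqref{err2} is thus $O^*(1/r!)$ uniformly in $N$, and this is summable over $r$. For fixed $r$ and $\bt$ we have $D(\bt)\to\infty$ as $N\to\infty$. The proposition follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{drop}, $S_r=0$ once $r$ is large in terms of $N$. Hence $S_1=\sum_{r\ge1}(S_r-S_{r+1})$, and Proposition \ref{errors} gives
\[
S_1=\sum_{r\ge1}M_r+o\big(2^{-N/2}\lambda^N\big).
\]
By Proposition \ref{zero} and \eqref{mu},
\[
2^{-N/2}|\SF(N)|=c_0(N)+S_1+o\big(2^{-N/2}\lambda^N\big).
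\]
Combining the two and multiplying by $2^{N/2}$ gives the expansion. The assertions about the coefficients are Lemma \ref{coefflem}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $f(x)=\sum_{N\ge1}|\SF(N)|x^N$ and $f_r(x)=\sum_{N\ge1}c_r(N)(\lambda_rx)^N$. As $c_r$ is periodic, $f_r$ is rational, and its poles are simple and lie on the circle $|x|=1/\lambda_r$. The mean of $c_r$ is non-zero, so $1/\lambda_r$ is one of them. By Theorem \ref{main}, $f-\sum_{r<R}f_r$ is analytic in $|x|<1/\lambda_R$ for every $R$. This gives the continuation to $|x|<1/\lambda$. The poles $1/\lambda_r$ accumulate at $1/\lambda$, so no larger disc is possible.

A linear recurrence with polynomial coefficients would give a linear differential equation for $f$ with polynomial coefficients \cite{Stanley}. Every pole of $f$ would then be a zero of the leading coefficient of that equation. This is impossible, since there are infinitely many poles.
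\end{proof}

\heading{Concluding remarks.} For $r=1$, formula \eqref{coeff} reads
\[
c_1(N)=\frac12\sum_{\substack{t\ge0\\ t\equiv N\ (\mathrm{mod}\ 3)}}\Big(\frac34\Big)^{t/3}G_1(N;\{t\}).
\]
Proposition \ref{bounded} bounds the tails of all these series explicitly, so each coefficient can in principle be computed to any accuracy. We have not carried out such a computation.

Theorem \ref{main} determines the order of the error after any fixed number of terms. It does not determine the order of the remainder left when the whole infinite series is subtracted. We also leave open whether the circle $|x|=1/\lambda$ is a natural boundary for the generating function.

\end{document}
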